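\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{repA}{Theorem \ref{thm:first}}
\newtheorem*{repB}{Theorem \ref{thm:second}}
\newtheorem*{repC}{Theorem \ref{thm:main}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{A Geometric Analysis of Finite Ball Packings:\\ Proof of the Sausage Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

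\begin{document}
\maketitle

\begin{abstract}
We study the smallest volume that the convex hull of $n$ non-overlapping unit balls in $\R^d$ can have. L.~Fejes T\'oth conjectured in 1975 that for every $d\ge5$ and every $n$, the minimum is attained by placing the balls in a row. This statement, the sausage conjecture, was proved by Betke and Henk for $d\geq 42$. We prove it for all $d\ge5$, with uniqueness of the minimizer and a quantitative remainder term. We bound $n$ by a weighted volume of the parallel bodies of $P$, the convex hull of the centers, and expand this volume using Steiner's formula. One choice of weight gives the inequality $n\le\sum_k V_k(P)/\kappa_k$, where $V_k$ is the $k$-th intrinsic volume and $\kappa_k$ is the volume of the $k$-dimensional unit ball. A second choice, combined with Rogers' simplex bound, gives an inequality suited to thick packings. Each inequality has just one coefficient that is too large, and these coefficients lie at opposite ends of the Steiner polynomial. Log-concavity of the intrinsic volumes then shows that one of the two inequalities always suffices.
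\end{abstract}

\section{Introduction}

Packing equal balls is among the oldest problems in geometry, and it is the basic model for a code with a prescribed minimum distance. Let $B_d$ be the unit ball of $\R^d$ and let $\kappa_d=\pi^{d/2}/\Gamma(d/2+1)$ be its volume, with $\kappa_0=1$.

\begin{definition*}
A \emph{packing} of $n\geq1$ unit balls is a set of centers $X\subset\R^d$ with $|X|=n$, such that $|x-y|\ge2$ for all distinct $x,y\in X$. We write $P=\conv X$. The \emph{volume of the packing} is the volume of the convex hull of the balls, which is the Minkowski sum $P\oplus B_d$.
\end{definition*}

\noindent Three kinds of packing are usually distinguished:
\begin{itemize}
\item[$\mathbf{(S)}$:] A \emph{sausage}, in which the centers are collinear and consecutive balls touch. Its volume is $\kappa_d+2(n-1)\kappa_{d-1}$.
\item[$\mathbf{(F)}$:] A \emph{flat packing}, in which $\dim P<d$.
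\item[$\mathbf{(C)}$:] A \emph{cluster}, in which $\dim P=d$.
\end{itemize}
The subject of this paper is the following problem of L.~Fejes T\'oth \cite{FT}.

\begin{conjecture*}[Sausage conjecture]
If $d\ge5$, then every packing of $n$ unit balls in $\R^d$ satisfies
\begin{equation}\label{eq:conj}
\Vol(P\oplus B_d)\ \ge\ \kappa_d+2(n-1)\kappa_{d-1}.
\end{equation}
\end{conjecture*}

\noindent Surveys may be found in \cite{GW,HW}. We recall the main known cases.

\subsection*{Dimensions two to four:}
A long sausage has density close to $\kappa_d/(2\kappa_{d-1})$. For $d=2,3,4$ the best lattice packing is denser than this, so large clusters violate \eqref{eq:conj}. The restriction $d\ge5$ is therefore necessary.

\subsection*{Flat packings:}
Betke, Gritzmann \& Wills \cite{BGW} proved \eqref{eq:conj} when $\dim P\le\frac7{12}(d-1)$, and Betke \& Gritzmann \cite{BG} proved it when $\dim P\le\min(9,d-1)$.

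\subsection*{Arbitrary packings:}
Gritzmann \cite{Gr} adapted the density function method of Blichfeldt \cite{Bl} to prove \eqref{eq:conj} up to a constant factor. Betke, Henk \& Wills \cite{BHW} proved the conjecture for $d\ge13387$ by estimating the part of $P\oplus B_d$ in each Voronoi cell. Betke \& Henk \cite{BH} refined this approach to reach $d\ge42$. Apart from a slight further reduction of this threshold reported by J.~H.~Chun, we know of no later progress.
\medskip

We prove the conjecture in all dimensions $d\ge5$. The plan comes from the work of Jog \& Anantharam \cite{JA} on power-constrained Gaussian channels. They bound the number of codewords in a convex set by the volume of a parallel body, and expand that volume by Steiner's formula. They then use the Alexandrov--Fenchel inequalities to control the dominant terms. We follow the same three steps with the centers as codewords. Since \eqref{eq:conj} is an exact inequality, we replace the single parallel body by a suitably chosen average of parallel bodies. The idea of integrating a function of the distance to a convex body goes back to Hadwiger \cite{Ha}, and our second bound uses the dissection of Voronoi cells due to Rogers \cite{Ro}. The results are described below.

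\subsection{Upper bounds on the number of balls}
Let $V_k(P)$ be the $k$-th intrinsic volume of $P$, and put
\begin{equation}\label{eq:wk}
w_k:=\kappa_{d-k}V_k(P),\qquad 0\le k\le d.
\end{equation}
Steiner's formula gives $\Vol(P\oplus B_d)=\sum_kw_k$, and $w_0=\kappa_d$. The conjecture thus reads
\begin{equation}\label{eq:goal}
2(n-1)\kappa_{d-1}\le w_1+w_2+\dots+w_d.
\end{equation}
Section \ref{sec:first} contains our first bound, which is valid in all dimensions.

\begin{repA}
Let $d\ge2$. Every packing of $n$ unit balls in $\R^d$ satisfies
\[
n\le\sum_{k=0}^d\frac{V_k(P)}{\kappa_k}.
\]
\end{repA}

Sausages attain equality. When this bound is written in the form \eqref{eq:goal}, the only coefficient exceeding $1$ is that of $w_d$. In Section \ref{sec:second} we prove a bound in which the only such coefficient is that of $w_1$.

\begin{repB}
Let $d\ge5$. Every packing of $n$ unit balls in $\R^d$ satisfies
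\[
2(n-1)\kappa_{d-1}\le\Big(1+\frac{d-1}{12}\Big)w_1+\frac9{10}w_2+\sum_{k=3}^dw_k.
\]
\end{repB}

\subsection{Lower bound on volume}
The sequence $w_k/\binom dk$ is log-concave, so $w_1$ and $w_d$ cannot both be large compared with the terms between them. In Section \ref{sec:main} this yields the main result.

\begin{repC}
Let $d\ge5$. Every packing of $n$ unit balls in $\R^d$ satisfies
\[
\Vol(P\oplus B_d)\ \ge\ \kappa_d+2(n-1)\kappa_{d-1}+\frac{\kappa_{d-2}}{60}V_2(P).
\]
In particular, the sausage conjecture is true, and sausages are the only packings of minimum volume.
\end{repC}

The only non-elementary results that we quote are Steiner's formula and the Alexandrov--Fenchel inequalities. The few numerical estimates are written out in Appendix \ref{app:second}.

\section{Weighted parallel volume}\label{sec:weights}

We use the following classical facts, for which see Schneider \cite[Chapters 4 and 7]{Sch}.

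\begin{theorem}[Steiner's formula and the Alexandrov--Fenchel inequalities]\label{thm:classical}
Let $P\subset\R^d$ be nonempty, compact and convex, and let $w_k$ be as in \eqref{eq:wk}. Then
\begin{equation}\label{eq:steiner}
\Vol(P\oplus sB_d)=\sum_{k=0}^dw_k\,s^{d-k}\qquad\text{for } s\ge0.
\end{equation}
We have $w_k>0$ for $k\le\dim P$ and $w_k=0$ for $k>\dim P$. The numbers $q_k=w_k/\binom dk$ satisfy
\begin{equation}\label{eq:AF}
q_k^2\ge q_{k-1}q_{k+1}\qquad\text{for }1\le k\le d-1.
\end{equation}
\end{theorem}

\begin{definition}
A \emph{weight} is a function $\varphi:[0,\infty)\to[0,1]$ of the form $\varphi(s)=\mathbb P(T\ge s)$, where $T$ is a positive random variable with $\E T^d<\infty$. Its \emph{moments} are $M_j=\E T^j$. Thus $M_0=1$, and $M_j=j\int_0^\infty\varphi(s)s^{j-1}\,ds$ for $j\ge1$.
\end{definition}

Averaging \eqref{eq:steiner} over $s=T$ gives
\begin{equation}\label{eq:weighted}
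\int_{\R^d}\varphi(\dist(z,P))\,dz=\E\Vol(P\oplus TB_d)=\sum_{k=0}^dM_{d-k}\,w_k.
\end{equation}
To count the balls, we bound the left side from below on each Voronoi cell.

Fix $x\in X$. Let $D_x$ be the set of points that are at least as close to $x$ as to any other center. For a unit vector $u$, let
\[
\rho(u)=\sup\{s: x+su\in D_x\}\in[1,\infty].
\]
The value $\rho(u)=1$ occurs for at most finitely many $u$. Let $\omega$ be the uniform probability measure on the unit sphere. In polar coordinates,
\begin{equation}\label{eq:polar}
\int_{D_x}\varphi(\dist(z,P))\,dz=\kappa_d\int I_\varphi(u)\,d\omega(u),
\end{equation}
where
\[
I_\varphi(u):=d\int_0^{\rho(u)}\varphi(\dist(x+su,P))\,s^{d-1}\,ds.
\]
For $\tau\in(0,\infty]$, define
\[
\Psi_\varphi(\tau):=d\int_0^\tau\varphi(s)s^{d-1}\,ds,
\qquad
\Psi_0(\tau):=\Big(\frac{\tau^2}{1+\tau^2}\Big)^{d/2},
\]
with $\Psi_0(\infty)=1$.

\begin{lemma}\label{lem:ray}
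Let $u$ be a unit vector with $\rho=\rho(u)>1$, and put $\tau=\sqrt{\rho^2-1}$. Then the following hold:
\begin{enumerate}
\item $\dist(x+su,P)\le s\sqrt{1-\rho^{-2}}\le\tau$ whenever $x+su\in D_x$ and $s\geq0$.
\item $I_\varphi(u)\ge\Psi_\varphi(\tau)/\Psi_0(\tau)$ for every weight $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate so that $x=0$, and write $a=\sqrt{1-\rho^{-2}}$. If $\rho=\infty$, then $a=1$, and part 1 holds because $0\in P$. Otherwise $\rho u$ lies on the bisector of $0$ and another center $y$. Since $|y|\ge2$,
\[
|\rho u-y/2|^2=\rho^2-|y|^2/4\le\rho^2-1.
\]
For $0\le s\le\rho$, the point $(s/\rho)(y/2)$ belongs to $P$. Its distance from $su$ is at most $(s/\rho)\tau=sa$, which proves part 1.

As $\varphi$ is nonincreasing,
\[
I_\varphi(u)\ge d\int_0^\rho\varphi(as)s^{d-1}\,ds=a^{-d}\,\Psi_\varphi(a\rho).
\]
Part 2 follows because $a\rho=\tau$ and $a^d=\Psi_0(\tau)$.
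\end{proof}

We shall also need some facts about the ratios
\[
m_d:=\frac{2\kappa_{d-1}}{\kappa_d}.
\]
The number $1/m_d$ is the limiting density of a long sausage.

\begin{lemma}[Proof in Appendix \ref{app:constants}]\label{lem:constants}
The following hold:
\begin{enumerate}
\item $m_d$ increases with $d$, and $m_dm_{d+1}=2(d+1)/\pi$. Hence $m_d\le\sqrt{2(d+1)/\pi}$. Also
\[
m_4=\frac{16}{3\pi},\qquad m_5=\frac{15}8,\qquad m_6=\frac{32}{5\pi},\qquad m_7=\frac{35}{16}.
\]
\item $\kappa_k\kappa_{d-k}\ge2\kappa_{d-1}$ for $1\le k\le d-1$.
\item If $d\ge5$, then $\kappa_k\kappa_{d-k}\ge\frac43\cdot2\kappa_{d-1}$ for $2\le k\le d-2$.
\end{enumerate}
\end{lemma}

\section{Upper-bounding the number of balls}\label{sec:first}

Lemma \ref{lem:ray} suggests looking for a weight with $\Psi_\varphi=\Psi_0$, so that every ray receives the same lower bound. Differentiating $\Psi_0$ shows that this weight is
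\begin{equation}\label{eq:phi0}
\varphi_0(s):=(1+s^2)^{-(d+2)/2}.
\end{equation}

\begin{theorem}\label{thm:first}
Let $d\ge2$. Every packing of $n$ unit balls in $\R^d$ satisfies
\begin{equation}\label{eq:first}
n\le\sum_{k=0}^d\frac{V_k(P)}{\kappa_k}.
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:ray}, $I_{\varphi_0}(u)\ge1$ for almost every $u$. The cells $D_x$ tile $\R^d$, so \eqref{eq:weighted} and \eqref{eq:polar} give
\[
n\kappa_d\le\sum_{k=0}^d\kappa_{d-k}M_{d-k}V_k(P),
\]
where the $M_j$ are the moments of $\varphi_0$. For $k<d$, the beta integral gives
\[
\kappa_{d-k}M_{d-k}=\int_{\R^{d-k}}\frac{dz}{(1+|z|^2)^{(d+2)/2}}
=\pi^{(d-k)/2}\,\frac{\Gamma(k/2+1)}{\Gamma(d/2+1)}=\frac{\kappa_d}{\kappa_k}.
\]
For $k=d$, both $\kappa_0M_0$ and $\kappa_d/\kappa_k$ equal $1$. Dividing by $\kappa_d$ proves \eqref{eq:first}.
\end{proof}

Subtract $V_0(P)/\kappa_0=1$ from both sides of \eqref{eq:first} and multiply by $2\kappa_{d-1}$. This gives
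\begin{equation}\label{eq:first-w}
2(n-1)\kappa_{d-1}\le\sum_{k=1}^d\frac{2\kappa_{d-1}}{\kappa_k\kappa_{d-k}}\,w_k.
\end{equation}
For $d\ge5$, Lemma \ref{lem:constants} turns this into
\begin{equation}\label{eq:A}
2(n-1)\kappa_{d-1}\le w_1+\frac34\sum_{k=2}^{d-2}w_k+w_{d-1}+m_d\,w_d.
\end{equation}

\begin{remark}
A flat packing has $w_d=0$. So \eqref{eq:first-w} and part 2 of Lemma \ref{lem:constants} already prove \eqref{eq:conj} for all flat packings, in every dimension $d\ge2$.
\end{remark}

\section{An upper bound for thick packings}\label{sec:second}

The coefficient $m_d$ in \eqref{eq:A} is too large because Theorem \ref{thm:first} allows the balls to fill the interior of $P$ with density one. Short rays are responsible for this loss. We shall now estimate the short rays together, using Rogers' method, and continue to estimate the long rays one at a time.

Let $\sigma_d$ be the fraction of a regular $d$-simplex of edge length $2$ that is covered by the unit balls centered at its vertices. Set
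\[
r:=\sqrt{\frac{2d}{d+1}},\qquad t:=\sqrt{r^2-1}=\sqrt{\frac{d-1}{d+1}}.
\]

\begin{theorem}\label{thm:second}
Let $d\ge5$. Every packing of $n$ unit balls in $\R^d$ satisfies
\begin{equation}\label{eq:B}
2(n-1)\kappa_{d-1}\le\Big(1+\frac{d-1}{12}\Big)w_1+\frac9{10}w_2+\sum_{k=3}^dw_k.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:second}]
The argument uses three lemmas, which are proved in Appendix \ref{app:second}. The first is Rogers' bound \cite{Ro}, restricted to the short rays of a cell.

\begin{lemma}[Proof in Appendix \ref{app:rogers}]\label{lem:rogers}
Fix $x\in X$ and let $U=\{u:\rho(u)\le r\}$. Then
\[
\int_U\rho(u)^d\,d\omega(u)\ge\frac{\omega(U)}{\sigma_d}.
\]
Moreover, $\sigma_d\ge r^{-d}$.
\end{lemma}

The second says that Rogers' bound lies below the density of a long sausage. This is false for $d=2,3,4$.

\begin{lemma}[Proof in Appendix \ref{app:sigma}]\label{lem:sigma}
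If $d\ge5$, then $m_d\,\sigma_d\le1$.
\end{lemma}

Write $m=m_d$. The two lemmas give $m\le r^d$. Since $\Psi_0(t)=t^d/r^d$, this implies $m\Psi_0(t)\le t^d$. We also have $t^d<1<m$. Hence the number
\[
c:=\frac{m-t^d}{1-\Psi_0(t)}
\]
satisfies $0<c\le m$. Define
\begin{equation}\label{eq:phi}
\varphi(s):=
\begin{cases}
1&\text{if }0\le s\le t,\\
c\,\varphi_0(s)&\text{if }s>t.
\end{cases}
\end{equation}
This is a weight, because $c\varphi_0(t)\le mr^{-d-2}<1$. For $\tau\ge t$ we have
\begin{equation}\label{eq:Psi}
\Psi_\varphi(\tau)=t^d+c\big(\Psi_0(\tau)-\Psi_0(t)\big)=m-c\big(1-\Psi_0(\tau)\big)\ge m\,\Psi_0(\tau).
\end{equation}
Taking $\tau=\infty$ shows that $M_d=m$.

Now fix a cell $D_x$. If $u\notin U$, then $\sqrt{\rho(u)^2-1}>t$. Part 2 of Lemma \ref{lem:ray} and \eqref{eq:Psi} then give $I_\varphi(u)\ge m$. If $u\in U$ and $\rho(u)>1$, then part 1 of Lemma \ref{lem:ray} shows that the whole ray lies within distance $t$ of $P$. The weight equals $1$ there, so $I_\varphi(u)=\rho(u)^d$. By Lemmas \ref{lem:rogers} and \ref{lem:sigma},
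\[
\int I_\varphi\,d\omega\ \ge\ \frac{\omega(U)}{\sigma_d}+m\big(1-\omega(U)\big)\ \ge\ m.
\]
By \eqref{eq:polar}, every cell therefore contributes at least $m\kappa_d=2\kappa_{d-1}$ to the left side of \eqref{eq:weighted}. The term $k=0$ on the right side is $M_dw_0=2\kappa_{d-1}$. Summing over the cells and subtracting this term, we obtain
\begin{equation}\label{eq:B-moments}
2(n-1)\kappa_{d-1}\le\sum_{k=1}^dM_{d-k}\,w_k.
\end{equation}
It remains to bound the moments, and only one of them has to be computed.

\begin{lemma}[Proof in Appendix \ref{app:moment}]\label{lem:moment}
If $d\ge5$, then the weight \eqref{eq:phi} has $M_{d-2}\le\frac9{10}$.
\end{lemma}

Recall that $M_j=\E T^j$ for a positive random variable $T$. Jensen's inequality gives
\[
M_j\le M_{d-2}^{\,j/(d-2)}\le1\qquad\text{for }0\le j\le d-2.
\]
The Cauchy--Schwarz inequality and Lemma \ref{lem:constants} give
\[
M_{d-1}\le\sqrt{M_{d-2}M_d}\le\sqrt{\frac9{10}}\,\Big(\frac{2(d+1)}\pi\Big)^{1/4}\le1+\frac{d-1}{12}.
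\]
To check the last step, note that its left side is a concave function of $d$. At $d=5$ this function is less than $1.327<\frac43$, and its derivative is less than $1.327/24<\frac1{12}$. Substituting these bounds into \eqref{eq:B-moments} proves \eqref{eq:B}.
\end{proof}

\section{Lower-bounding the volume}\label{sec:main}

We can now combine the two bounds.

\begin{theorem}\label{thm:main}
Let $d\ge5$. Every packing of $n$ unit balls in $\R^d$ satisfies
\begin{equation}\label{eq:main}
\Vol(P\oplus B_d)\ \ge\ \kappa_d+2(n-1)\kappa_{d-1}+\frac{\kappa_{d-2}}{60}V_2(P).
\end{equation}
In particular, the sausage conjecture is true, and sausages are the only packings of minimum volume.
\end{theorem}

\begin{proof}
Define the excess volume
\[
\Delta:=\Vol(P\oplus B_d)-\kappa_d-2(n-1)\kappa_{d-1}=\sum_{k=1}^dw_k-2(n-1)\kappa_{d-1}.
\]
We must show that $\Delta\ge w_2/60$.

\medskip
\noindent\textbf{The case of $w_2>(d-1)w_1$.} Theorem \ref{thm:second} gives
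\[
\Delta\ \ge\ \frac{w_2}{10}-\frac{d-1}{12}\,w_1\ \ge\ \frac{w_2}{10}-\frac{w_2}{12}=\frac{w_2}{60}.
\]

\medskip
\noindent\textbf{The case of $w_2\le(d-1)w_1$.} We claim that
\begin{equation}\label{eq:claim}
(m_d-1)\,w_d\le\frac7{30}\,(w_{d-2}+w_{d-3}).
\end{equation}
This is clear if $w_d=0$, so suppose that $\dim P=d$. Then all the numbers $q_k=w_k/\binom dk$ are positive, and the assumption of this case says that $q_2\le2q_1$. By \eqref{eq:AF}, the ratios $q_{k+1}/q_k$ are nonincreasing. Hence $q_{k+1}\le2q_k$ for every $k\ge1$. In particular $q_{d-2}\ge w_d/4$ and $q_{d-3}\ge w_d/8$, so
\[
w_{d-2}+w_{d-3}\ge A_d\,w_d,\qquad\text{where } A_d:=\frac14\binom d2+\frac18\binom d3.
\]
For $d=5$ we have $\frac7{30}A_5=\frac7{30}\cdot\frac{15}4=\frac78=m_5-1$. For $d\ge6$ we have
\[
A_d\ge\Big(\frac58+\frac5{12}\Big)d>d,
\qquad
m_d-1\le\sqrt{\frac{2(d+1)}\pi}-1\le\frac d5<\frac{7d}{30}.
\]
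This proves \eqref{eq:claim}.

Since $d\ge5$, the indices $d-3$ and $d-2$ both lie between $2$ and $d-2$. Inequalities \eqref{eq:A} and \eqref{eq:claim} therefore give
\[
\Delta\ \ge\ \frac14\sum_{k=2}^{d-2}w_k-(m_d-1)w_d\ \ge\ \Big(\frac14-\frac7{30}\Big)\sum_{k=2}^{d-2}w_k\ \ge\ \frac{w_2}{60}.
\]

\medskip
This establishes \eqref{eq:main} in both cases. Finally, suppose that $\Delta=0$. Then $V_2(P)=0$, so $P$ is a point or a segment, of some length $L$. Its packing has volume $\kappa_d+L\kappa_{d-1}$, which forces $L=2(n-1)$. Consecutive centers are then at distance exactly $2$, and the packing is a sausage.
\end{proof}

\section{Conclusion}

We have shown that for $d\ge5$, the sausage is the unique packing of $n$ unit balls whose convex hull has minimum volume. The proof rests on three properties:
\begin{itemize}
\item[$\mathbf A$:] Along a ray of a Voronoi cell, the distance to $P$ is controlled by the length of the ray alone.
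\item[$\mathbf B$:] For $d\geq5$, the short rays of a cell enclose, on average, at least the volume per ball of a long sausage.
\item[$\mathbf C$:] The normalized coefficients of the Steiner polynomial form a log-concave sequence.
\end{itemize}
Property $\mathbf{(A)}$ gave Theorem \ref{thm:first}, which handles thin packings. Together with property $\mathbf{(B)}$, it gave Theorem \ref{thm:second}, which handles thick ones. Property $\mathbf{(C)}$ showed that every packing belongs to one of these two classes.

Equation \eqref{eq:weighted} applies equally to the parallel bodies $P\oplus sB_d$ with $s\ne1$. It would be interesting to find the full range of $s$ for which sausages minimize their volume, which is the parametric problem of \cite{BHW}. Our argument also does not decide whether the $k$-th term of \eqref{eq:first} can be multiplied by $\sigma_k$, as Oler's inequality \cite{Ol} permits in the plane.

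\section*{Appendices}
\appendix

\section{Proofs for Section \ref{sec:weights}}

\subsection{Proof of Lemma \ref{lem:constants}}\label{app:constants}
The Gamma function is strictly log-convex, so $\kappa_j$ is strictly log-concave in $j$ and $m_d$ is increasing. The recursion $\kappa_{d+1}=2\pi\kappa_{d-1}/(d+1)$ gives $m_dm_{d+1}=2(d+1)/\pi$. The listed values follow from $m_1=1$. This proves part 1.

The sequence $k\mapsto\kappa_k\kappa_{d-k}$ is log-concave and symmetric about $d/2$. On $1\le k\le d-1$ it is therefore at least $\kappa_1\kappa_{d-1}=2\kappa_{d-1}$, which is part 2. On $2\le k\le d-2$ it is at least $\pi\kappa_{d-2}$. For $d\ge5$,
\[
\frac{\pi\kappa_{d-2}}{2\kappa_{d-1}}=\frac\pi4\,m_{d-1}\ge\frac\pi4\,m_4=\frac43,
\]
which is part 3.

\section{Proofs for Section \ref{sec:second}}\label{app:second}

Throughout this appendix, $\lambda=(\lambda_1,\dots,\lambda_d)$ is uniformly distributed on the simplex $\{\lambda_i\ge0,\ \sum_i\lambda_i=1\}$. We use the following observation. Suppose that $z_1,\dots,z_d$ are linearly independent and that their convex hull does not meet the interior of $B_d$. Then
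\begin{equation}\label{eq:fraction}
\frac{\Vol(B_d\cap\conv\{0,z_1,\dots,z_d\})}{\Vol(\conv\{0,z_1,\dots,z_d\})}=\E\Big|\sum_i\lambda_iz_i\Big|^{-d}.
\end{equation}
Indeed, a uniform point of this simplex is $\xi^{1/d}\sum_i\lambda_iz_i$, where $\xi$ is uniform on $[0,1]$ and independent of $\lambda$.

\subsection{Proof of Lemma \ref{lem:rogers}}\label{app:rogers}
The argument is that of Rogers \cite{Ro}, applied to a truncated cell one facet at a time. Put $r_k^2=2k/(k+1)$, so that $r_d=r$.

Let $v_0=0,v_1,\dots,v_d$ be the vertices of a regular simplex of edge length $2$, and let $e_i$ be the centroid of $v_0,\dots,v_i$. Then $\langle e_i,e_j\rangle=r_i^2$ for $1\le i\le j\le d$. The barycentric subdivision cuts the regular simplex into congruent copies of $\conv\{0,e_1,\dots,e_d\}$. Each copy meets the interior of only the ball centered at its own vertex. Hence \eqref{eq:fraction} gives
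\begin{equation}\label{eq:sigma-e}
\sigma_d=\E\Big|\sum_i\lambda_ie_i\Big|^{-d}.
\end{equation}
Since $|e_i|\le r$ for all $i$, we obtain $\sigma_d\ge r^{-d}$.

Now translate so that $x=0$. Let $Q$ be a bounded polytope containing $rB_d$, and let $D=D_x\cap Q$. We claim that every face of $D$ of codimension $k\geq1$ is at distance at least $r_k$ from the origin. This is clear if the face lies in the boundary of $Q$. Otherwise it lies in at least $k$ of the bisectors defining $D_x$. Each of its points $z$ is then at distance $|z|$ from $k+1$ centers $x_0,\dots,x_k$, and
\[
2k(k+1)\le\sum_{i<j}|x_i-x_j|^2\le(k+1)\sum_i|x_i-z|^2=(k+1)^2|z|^2.
\]
This proves the claim.

Fix a facet $F_1$ of $D$. For a flag of faces $F_1\supset F_2\supset\dots\supset F_d$, with $F_i$ of codimension $i$, let $z_i$ be the point of $F_i$ nearest to the origin. Every face of positive dimension is tiled by the nondegenerate pyramids that join its nearest point to its own facets. By induction, the nondegenerate simplices $\conv\{0,z_1,\dots,z_d\}$ tile the pyramid $\conv(\{0\}\cup F_1)$.

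For $i\le j$ we have $z_j\in F_i$, so the nearest point property gives
\[
\langle z_i,z_j\rangle\ge|z_i|^2\ge r_i^2=\langle e_i,e_j\rangle.
\]
Therefore $|\sum_i\lambda_iz_i|\ge|\sum_i\lambda_ie_i|$ for every $\lambda$. By \eqref{eq:fraction} and \eqref{eq:sigma-e}, the ball $B_d$ covers at most a fraction $\sigma_d$ of each simplex. The same is then true of the pyramid over $F_1$.

Sum over those facets of $D$ that lie in bisectors. The corresponding directions form the set $U_Q=\{u:\rho(u)<\infty,\ \rho(u)u\in Q\}$, up to a null set. We obtain
\[
\kappa_d\,\omega(U_Q)\le\sigma_d\,\kappa_d\int_{U_Q}\rho(u)^d\,d\omega(u).
\]
Let $Q$ run through a decreasing sequence of polytopes with intersection $rB_d$. Then $U_Q$ decreases to $U$, and the lemma follows by dominated convergence.

\subsection{Proof of Lemma \ref{lem:sigma}}\label{app:sigma}
The vertices $v_1,\dots,v_d$ above satisfy $|v_i|^2=4$ and $\langle v_i,v_j\rangle=2$ for $i\ne j$. Hence $|\sum_i\lambda_iv_i|^2=2(1+S)$, where $S=\sum_i\lambda_i^2\ge1/d$. Applying \eqref{eq:fraction} at each of the $d+1$ vertices gives
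\begin{equation}\label{eq:sigma-S}
\sigma_d=(d+1)\,2^{-d/2}\,\E(1+S)^{-d/2}.
\end{equation}
The moments of the uniform distribution on the simplex give
\[
\E S=\frac2{d+1},\qquad \E S^2=\frac{4(d+5)}{(d+1)(d+2)(d+3)}.
\]
Thus $\Var S=1/126$ for $d=5$, and $\Var S=5/882$ for $d=6$.

Expand $(1+S)^{-d/2}$ to first order about $\E S$. On $[1/d,\infty)$, its second derivative is largest at $1/d$. Taylor's theorem therefore gives
\[
\E(1+S)^{-d/2}\le\Big(\frac{d+1}{d+3}\Big)^{d/2}+\frac{d(d+2)}8\Big(\frac d{d+1}\Big)^{d/2+2}\Var S.
\]
For $d=5$, this yields
\begin{align*}
\sigma_5&\le\frac6{\sqrt{32}}\bigg[\Big(\frac34\Big)^{5/2}+\frac{35}8\Big(\frac56\Big)^{9/2}\frac1{126}\bigg]\\
&<1.06067\,(0.48714+0.01529)<0.5330<\frac8{15}=\frac1{m_5}.
\end{align*}
For $d=6$, it yields
\[
\sigma_6\le\frac78\bigg[\Big(\frac79\Big)^3+6\Big(\frac67\Big)^5\frac5{882}\bigg]<0.426<\frac{5\pi}{32}=\frac1{m_6}.
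\]

For $d\ge7$ it is enough to use $S\ge1/d$ in \eqref{eq:sigma-S}. When $d=7$, this gives
\[
\sigma_7\le8\Big(\frac7{16}\Big)^{7/2}<0.444<\frac{16}{35}=\frac1{m_7}.
\]
When $d\ge8$, Lemma \ref{lem:constants} gives
\[
m_d\,\sigma_d\le\sqrt{\frac2\pi}\;(d+1)^{3/2}\,2^{-d/2}\,\Big(1+\frac1d\Big)^{-d/2}.
\]
The right side is less than $0.85$ at $d=8$. Both $(d+1)^{3/2}2^{-d/2}$ and $(1+1/d)^{-d/2}$ decrease for $d\ge8$, which completes the proof.

\subsection{Proof of Lemma \ref{lem:moment}}\label{app:moment}
Put $b=t^2/(1+t^2)=(d-1)/(2d)$, so that $\Psi_0(t)=b^{d/2}$. The substitution $y=s^2/(1+s^2)$ gives
\begin{align*}
(d-2)\int_t^\infty\varphi_0(s)s^{d-3}\,ds
&=\frac{d-2}2\int_b^1y^{d/2-2}(1-y)\,dy\\
&=\frac2d\big(1-b^{d/2}\big)-b^{d/2-1}(1-b).
\end{align*}
By the definitions of $\varphi$ and $c$,
\begin{equation}\label{eq:Md2}
M_{d-2}=t^{d-2}+(m_d-t^d)\,\theta_d,
\qquad\text{where }\ \theta_d:=\frac2d-\frac{b^{d/2-1}(1-b)}{1-b^{d/2}}.
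\end{equation}
For $5\le d\le10$, the following table evaluates \eqref{eq:Md2}. All entries are rounded upward.
\begin{center}
\begin{tabular}{ccccccc}
\toprule
$d$&5&6&7&8&9&10\\
\midrule
$t^{d-2}$&0.5444&0.5103&0.4872&0.4706&0.4580&0.4482\\
$m_d-t^d$&1.5122&1.6728&1.8222&1.9623&2.0946&2.2203\\
$\theta_d$&0.2312&0.2242&0.2133&0.2012&0.1889&0.1771\\
\midrule
$M_{d-2}$&0.895&0.886&0.876&0.866&0.854&0.842\\
\bottomrule
\end{tabular}
\end{center}

Now let $d\ge11$. The inequalities $\frac2d\le\log\frac{d+1}{d-1}\le\frac2{d-1}$ give
\[
t^{d-2}\le e^{-(d-2)/d}\le e^{-9/11}<0.442,
\qquad
t^d\ge e^{-d/(d-1)}\ge e^{-1.1}>0.33.
\]
Using $\theta_d\le2/d$ and Lemma \ref{lem:constants}, we get
\[
M_{d-2}\le0.442+\frac2d\bigg(\sqrt{\frac{2(d+1)}\pi}-0.33\bigg).
\]
The last term decreases with $d$ and is less than $0.443$ at $d=11$. Hence $M_{d-2}<0.9$ in all cases.

\begin{thebibliography}{99}

\bibitem{FT}
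L.~Fejes T\'oth, ``Research problem 13,'' {\em Periodica Mathematica Hungarica}, vol.~6, pp.~197--199, 1975.

\bibitem{GW}
P.~Gritzmann and J.~M. Wills, ``Finite packing and covering,'' in {\em Handbook of Convex Geometry}, pp.~861--897, North-Holland, 1993.

\bibitem{HW}
M.~Henk and J.~M. Wills, ``Packings, sausages and catastrophes,'' {\em Beitr\"age zur Algebra und Geometrie}, vol.~62, pp.~265--280, 2021.

\bibitem{BGW}
U.~Betke, P.~Gritzmann, and J.~M. Wills, ``Slices of L.~Fejes T\'oth's sausage conjecture,'' {\em Mathematika}, vol.~29, pp.~194--201, 1982.

\bibitem{BG}
U.~Betke and P.~Gritzmann, ``\"Uber L.~Fejes T\'oths Wurstvermutung in kleinen Dimensionen,'' {\em Acta Mathematica Hungarica}, vol.~43, pp.~299--307, 1984.

\bibitem{Gr}
P.~Gritzmann, ``Finite packing of equal balls,'' {\em Journal of the London Mathematical Society (2)}, vol.~33, pp.~543--553, 1986.

\bibitem{Bl}
H.~F. Blichfeldt, ``The minimum value of quadratic forms, and the closest packing of spheres,'' {\em Mathematische Annalen}, vol.~101, pp.~605--608, 1929.

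\bibitem{BHW}
U.~Betke, M.~Henk, and J.~M. Wills, ``Finite and infinite packings,'' {\em Journal f\"ur die reine und angewandte Mathematik}, vol.~453, pp.~165--191, 1994.

\bibitem{BH}
U.~Betke and M.~Henk, ``Finite packings of spheres,'' {\em Discrete \& Computational Geometry}, vol.~19, pp.~197--227, 1998.

\bibitem{JA}
V.~Jog and V.~Anantharam, ``A geometric analysis of the AWGN channel with a $(\sigma,\rho)$-power constraint,'' arXiv:1504.05182, 2015.

\bibitem{Ha}
H.~Hadwiger, ``Das Wills'sche Funktional,'' {\em Monatshefte f\"ur Mathematik}, vol.~79, pp.~213--221, 1975.

\bibitem{Ro}
C.~A. Rogers, ``The packing of equal spheres,'' {\em Proceedings of the London Mathematical Society (3)}, vol.~8, pp.~609--620, 1958.

\bibitem{Sch}
R.~Schneider, {\em Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press, 2014.

\bibitem{Ol}
N.~Oler, ``An inequality in the geometry of numbers,'' {\em Acta Mathematica}, vol.~105, pp.~19--48, 1961.

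\end{thebibliography}

\end{document}
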